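# Stability Theorems for Spaces of Sections of Fano Fibrations

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Sigma$ be a smooth projective curve and $X$ a smooth projective variety. Over $\mathbb C$, a stability theorem for $X$ says that the homology of the space of based holomorphic maps $\Sigma\to X$ stops changing as the degree grows, and agrees with that of the space of continuous maps. Segal [Se] proved the first such theorem, for $\mathbb P^n$. Boyer, Hurtubise and Milgram [BHM] proved one for $\Sigma=\mathbb P^1$, with a range linear in the degree, whenever a solvable group acts on $X$ with a free open orbit. They asked how general the target can be.

Recently Beraldo [Be] showed that for $\Sigma=\mathbb P^1$ and every rationally connected $X$, a suitable limit of the holomorphic mapping spaces is $\Omega^2X$. This gives no range. Indeed stability in finite degree fails for a cubic threefold, where multiple covers of lines form extra components.

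The range is what matters in arithmetic. A variety over $\mathbb F_q(\Sigma)$ spreads out to a fibration over $\Sigma$, in general far from constant, and its rational points are the sections. Batyrev observed that Manin's conjecture [FMT] on the number of points of bounded height would be explained if the spaces of sections were irreducible of the expected dimension and if the Lang–Weil estimate were uniform in the height. Ellenberg and Venkatesh [EV] proposed linear homological stability as the source of that uniformity.

Results in this direction have relied on explicit descriptions of the curves. One has principal parts in [BHM], the circle method for hypersurfaces in exponentially many variables [Lee, BS], and a sieve for certain quartic del Pezzo surfaces [DLTT, Ta]. One is led to ask:

**Question.** Do Batyrev's geometric hypotheses alone imply a stability theorem, for an arbitrary fibration over an arbitrary curve?

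We show that they do in Picard rank one, once "expected dimension" is given a quantitative form. Moreover they need only be imposed on the rational curves of the generic fibre.

Let $X$ be a smooth Fano variety of dimension $n\ge2$ over an algebraically closed field, with a very ample $L$ such that $-K_X\sim_{\mathbb Q}\iota L$. Let $\mathrm{Mor}_j$ be the space of maps $g:\mathbb P^1\to X$ of $L$-degree $j$, and let $\mu(g)$ be the least degree of a summand of $g^*T_X$. We say that $X$ satisfies *Batyrev's conditions* if:

* **(B1)** Every rational curve on $X$ has anticanonical degree at least $3$.
* **(B2)** There are $\delta>0$ and $C_0$ such that $\dim\{g\in \mathrm{Mor}_j:\mu(g)<\delta j\}\le(1-\delta)\iota j+C_0$ for all $j$.
* **(B3)** There is $\nu\geq 1$ such that, for large $j$, $\mathrm{Mor}_j$ is irreducible if $\nu\mid j$ and empty otherwise.

These do not depend on the choice of $L$. Condition (B2) is a geometric form of Peyre's notion of freeness [Pe].

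Now let $X$ be defined over $k(\Sigma)$, with $k$ algebraically closed, and let $\mathcal X\to\Sigma$ be a model (see §2). Fix $b\in\Sigma$, a point $y\in\mathcal X_b$, an effective divisor $D\not\ni b$, and a section $\gamma$ over $D$. Let $M_d(D)$ be the space of unobstructed sections $f$ of degree $d$ with $f(b)=y$ and $f|_D=\gamma$. Homology is étale, with coefficients $\Lambda=\mathbb Z/\ell^r$ and $\ell\neq\operatorname{char}k$.

**Theorem A** [Homology Stability Theorem]. *Suppose that $X$ satisfies Batyrev's conditions over $\overline{k(\Sigma)}$, and let $e$ be a sufficiently large multiple of $\nu$. There are a dense open set $P\subset\Sigma$ and constants $c,c'$ with the following property. For $b\in P$ and all $y,D,\gamma$, the stabilization map*
$$s:H_i(M_{d-e}(D))\longrightarrow H_i(M_d(D))$$
*is bijective for $i<t$ and surjective for $i=t$, provided that $d\ge c(t+1)+c'\deg D$.*

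The genus, the characteristic and the singular fibres are unrestricted. Our second result is the asymptotic formula predicted by Manin, with a power saving.

**Theorem B** [Counting Theorem]. *Let $X$ be a variety over a global function field $\mathbb F(\Sigma)$ which satisfies Batyrev's conditions over the algebraic closure, and fix a model. There are $\theta>0$ and a finite extension $\mathbb F'/\mathbb F$ such that, for every finite field $\mathbb F_q\supset\mathbb F'$,*
$$\#\{f\in X(\mathbb F_q(\Sigma)):\deg f^*L=d\}=c_d\,q^{\iota d}+O\big(q^{(\iota-\theta)d}\big)\qquad(d\to\infty).$$
*The constants $c_d\ge0$ depend only on $q$ and on $d$ modulo $\nu$, and are not all zero.*

Here $q^{\iota d}$ is the anticanonical height, and $q$ is fixed as $d$ grows.

The hypotheses hold when $X$ has no accumulating subvarieties. For $Y\subset X$, the Fujita invariant $a(Y)$ is the least $a$ such that $K_{\tilde Y}-aK_X$ is pseudo-effective on a resolution $\tilde Y$.

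**Theorem C.** *(i) A complex Fano manifold of dimension at least $2$, with $H_2(X;\mathbb Z)\cong\mathbb Z$ and $a(Y)<1$ for every proper subvariety $Y$ of positive dimension, satisfies Batyrev's conditions.*

*(ii) Let $B$ be an integral scheme of finite type over $\mathbb Z$. If the geometric generic fibre of a smooth projective family over $B$ satisfies Batyrev's conditions, then so does every geometric fibre over a dense open subset of $B$.*

Jovinelly, Lehmann and Riedl [JLR] proved that $a(Y)<1$ for all proper subvarieties of a general complex hypersurface of degree at most $m-2$ in $\mathbb P^m$. Applying Theorem C to the universal family gives:

**Corollary D.** *Let $m\ge4$ and $2\le r\le m-2$. There is a nonzero integer polynomial $\Delta$ in the coefficients of a form of degree $r$ in $m+1$ variables with the following property. Theorem B applies to the hypersurface $\Phi=0$ for every form $\Phi$, over any global function field, with $\Delta(\Phi)\ne0$.*

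For maps from $\mathbb P^1$ to a manifold as in Theorem C(i), Beraldo's theorem identifies the stable homology with that of $\Omega^2X$ (Corollary 7.1). We do not identify the stable homology in general, so we do not prove that $c_d$ is Peyre's constant. We also leave open higher Picard rank and targets with accumulating subvarieties.

The proof of Theorem A runs as follows. By Artin vanishing, the low-dimensional homology of $M_d$ is carried by sections which bubble over a chosen point $p$. Near such a bubble there is a local substitute for the principal parts of [BHM], given by the finite-dimensional model of Grinberg–Kazhdan and Drinfeld [Dr]. It shows that the first nonzero relative group of $s$ is generated by attaching one bubble at $p$. Sliding that bubble to $b$ turns it into a stabilization, so the group vanishes. Showing that one map is both onto and zero on relative groups is a familiar device in homological stability; see [GKR].

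Sections 2 and 3 contain the geometry, and §§4–7 the proofs of the theorems.

## §2. Sections and Quasimaps

*(i) Models*

**Definition 2.1.** A *model* of $X$ is an integral flat projective scheme $\mathcal X\to\Sigma$ with generic fibre $X$, together with a very ample line bundle $L$ on $\mathcal X$ such that $-K_X\sim_{\mathbb Q}\iota L|_X$. We require that every section over the algebraic closure of the constant field lie in the smooth locus of $\mathcal X\to\Sigma$.

Models exist by Néron smoothening [BLR, §3.1]. We regard $\mathcal X$ as a subscheme of $\Sigma\times\mathbb P^N$ and write $T$ for its relative tangent sheaf. On the smooth locus $\det T$ and $\iota L$ differ by a vertical divisor. Hence a section of degree $d=\deg f^*L$ has $\deg f^*T=\iota d+O(1)$.

A section is *$m$-free* if $H^1(f^*T\otimes\mathcal N^{-1})=0$ for all line bundles $\mathcal N$ of degree at most $m$. In the definition of $M_d(D)$, *unobstructed* means $H^1(f^*T(-D-b))=0$. Thus $M_d(D)$ is smooth, and its components have dimension
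$$\iota d-n\deg D+O(1).\tag{2.2}$$

A *quasimap* of degree $d$ is a line bundle $\mathcal L$ of degree $d$ with a nonzero vector $F\in H^0(\mathcal L)^{N+1}$ satisfying the equations of $\mathcal X$. Quasimaps form a projective scheme $Q_d$. We write $F=(h,B)$, where $B$ is the divisor of common zeros, or *base points*, and $h$ is the remaining section, the *handle*.

Choose a graded presentation of $T$ with generators in a single degree, so that $T\otimes L^a$ is globally generated. We may take $a$ as large as we please. Evaluating the presentation matrix at $F$ defines a coherent sheaf $\mathcal T_F$ on $\Sigma$, compatibly with base change. It maps onto $h^*T(-aB)$ with torsion kernel. Hence
$$H^1(\mathcal T_F(-D-b))=H^1(h^*T(-aB-D-b)).\tag{2.3}$$
We call $F$ *regular* if this group vanishes. The left side shows that regularity is an open condition.

We shall repeatedly shrink an open set $P\subset\Sigma$, so that the fibres over $P$ are smooth and share finitely many constructible properties of the geometric generic fibre. The first of these is (B1).

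When a section degenerates to a quasimap, the degree lost at a base point is carried by rational curves in the fibre. So base points in $P$ of limits of sections have multiplicity at least $3/\iota$. For the same reason, if $p\in P$, sections $f$ near $(h,jp)$ have $\deg f^*T=\deg h^*T+\iota j$.

*(ii) The dimension estimate*

We now pass from rational curves of bounded degree in one fibre to sections of all degrees. In characteristic zero, estimates of this kind are due to Lehmann, Riedl and Tanimoto [LRT].

**Proposition 2.4.** *Assume (B1) and (B2). There is $\varepsilon>0$ such that the sections of degree $d$ which are not $\varepsilon d$-free form a set of dimension at most $(1-\varepsilon)\iota d+O(1)$.*

**Proof.** We may assume $\delta\le 2/3$. Choose $\eta>0$ with $(1-\eta)(a+\delta)\ge a+\delta/2$. Let $\lambda$ be a large integer, to be chosen. Take $p\in P$ such that $\mathcal X_p$ satisfies the estimate (B2) for $j\le\lambda$.

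Let $\mathcal P$ consist of $0$ and the polynomial vectors $u(w)g(w)$, where $g$ represents a map $\mathbb P^1\to\mathcal X_p$ of degree $j\le\lambda$, $\deg u\le\lambda-j$, and every nonzero root of $u$ has multiplicity at least $3/\iota$. Call such a vector *good* if $j\ge(1-\eta)\lambda$ and $\mu(g)\ge\delta j$. Free maps of degree $j$ have $\iota j+n$ parameters, and $u$ has at most $\iota(\lambda-j)/3+1$. So
$$\dim\mathcal P\le\iota\lambda+C_1,\qquad\dim\mathcal P^{\rm not\ good}\le(1-\varepsilon_1)\iota\lambda+C_1,$$
with $\varepsilon_1>0$ and $C_1$ independent of $\lambda$.

Let $W$ be an irreducible family of sections that are not $\varepsilon d$-free, where $\varepsilon\le\delta/4$. At the cost of $O(1)$ dimensions we fix $\mathcal L$. Expand $F=\sum F_iz^i$ at $p$. The coefficients $F_0,\dots,F_d$ determine $F$ linearly.

Put $r=\lfloor d/\lambda\rfloor$. Let $\omega$ be the convex function which has slope $-(r-i)$ on $[i\lambda,(i+1)\lambda]$ for $0\le i<r$, and which vanishes on $[r\lambda,d]$. Degenerate the closed cone over $W$ by the one-parameter group with weights $\omega$. The limit has the same dimension. Each of its points is the reduction of $(\tau^{-\omega(i)}F_i)_{i\le d}$ for some point $F$ of $W$ over a valued extension of $k((\tau))$.

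For $1\le v\le r$, the coefficients in the block of slope $-v$ form a polynomial vector $G_v$. Up to a monomial factor, $G_v$ is the reduction of a scalar multiple of $F(\tau^vw)$. Hence $G_v\in\mathcal P$.

By Serre duality, the section $f$ defined by $F$ has a quotient line bundle $f^*T\to\mathcal N$ of degree at most $\varepsilon d+O(1)$. Take a semistable model of $\Sigma$ which contains the components with coordinates $z/\tau^v$, and over which the resulting map to $\mathbb P(T)$ extends. Then $\mathcal N\otimes L^a$ has nonnegative degree on every component. If $G_v$ is good, its degree on the corresponding component is at least $(a+\delta/2)\lambda$. So the number $r'$ of good blocks satisfies
$$r'(a+\delta/2)\lambda\le(a+\delta/4)d+O(1).$$
Thus at least $\rho r-O(1)$ blocks are not good, where $\rho=\delta/(4a+2\delta)$. Therefore
$$\dim W\le r(\iota\lambda+C_1)-\rho r\varepsilon_1\iota\lambda+O(1).$$
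Choose $\lambda$ with $C_1\le\rho\varepsilon_1\iota\lambda/2$, and take $\varepsilon\le\rho\varepsilon_1/2$. ∎

In particular, the sections of degree $d$ have dimension at most $\iota d+O(1)$.

**Corollary 2.5.** *After decreasing $\varepsilon$, the following holds whenever $\deg D+1\le\varepsilon d$. The limits of sections in $Q_d$ which are not regular form a set of dimension at most $(1-\varepsilon)\iota d+O(1)$.*

**Proof.** A base divisor of degree $j$ has at most $\iota j/3+O(1)$ parameters, while the handle has lost $\iota j$. This settles the case where $j$ exceeds a small multiple of $d$. Otherwise (2.3) and Proposition 2.4 apply to the handle. ∎

## §3. Principal Parts at Base Points

*(i) Local models*

Let $F=(h,B)$ be regular and let $x\in\Sigma$. Near $h(x)$, the scheme $\mathcal X$ is cut out by $N-n$ homogeneous equations $\Phi$. We can split the homogeneous coordinates as $(u,v)$, with $n+1$ coordinates $u$, so that $\mathbf d=\det(\partial\Phi/\partial v)$ is nonzero at $h(x)$. Finitely many such charts suffice, and we arrange that $0<3\deg\mathbf d\le a$.

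Let $D_x$ be the part of $D+b$ supported at $x$. Following [Dr], let $Z_x$ be the scheme of finite type parametrizing:

* an effective divisor $A$ near $x$, of degree $\deg\mathbf d\cdot\operatorname{mult}_xB$;
* a vector $\bar u$ modulo $3A+D_x$ and a vector $\bar v$ modulo $2A+D_x$;

subject to the conditions that $\mathbf d(\bar u,\bar v)$ generate the ideal of $A$, and that
$$\operatorname{adj}(\partial\Phi/\partial v)\cdot\Phi(\bar u,\bar v)\equiv0\pmod{3A+D_x}.$$

For every lift $u$ of $\bar u$ to the completion along $A+D_x$, there is a unique lift $v$ of $\bar v$ with $\Phi(u,v)=0$. To see this, let $\alpha$ and $\beta$ be equations of $A$ and $D_x$, and write $v=\bar v+\alpha^2\beta w$. Multiply the equation by the adjugate and divide by $\alpha^3\beta$. It becomes $(\text{unit})\,w+\text{const}+\alpha(\cdots)=0$, to which Hensel's lemma applies.

Fix a finite set of points $x$ containing the support of $B+D+b$. For a quasimap near $F$, take $A$ to be the part of the divisor of $\mathbf d$ near $x$, and choose a trivialization of $\mathcal L$ on $3A+D_x$. These choices form a smooth neighbourhood $\tilde Q\to Q_d$ of $F$.

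**Proposition 3.1.** *The map $\tilde Q\to\prod_xZ_x$ is smooth at the points over $F$.*

**Proof.** We use the infinitesimal criterion. Across a small extension of Artin rings, the prescribed local data lift to the formal disc at each $x$, by the preceding remark. Elsewhere the section lifts locally, because it lies in the smooth locus.

At $x$ we may change $u$ arbitrarily to order $3A+D_x$, and $3A\le aB$. So the local lifts form a torsor under a sheaf containing $h^*T(-aB-D-b)$ with torsion quotient. Its $H^1$ vanishes by (2.3), and the lifts patch. ∎

The same proof applies to quasimaps on a family of nodal curves obtained by attaching trees to $\Sigma$ at $b$, with base points away from the trees. One then obtains a smooth map to the product of $\prod Z_x$ with the base of the family.

The base scheme near $x$ is contained in $A$, so it is defined on $Z_x$. So is the condition imposed on sections along $D_x$. Let $\mathcal F$ be the derived direct image of $\Lambda$ under $M_d(D)\to Q_d$. Smooth base change and the Künneth formula give:

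**Corollary 3.2.** *Near a regular quasimap, $\mathcal F$ is the pullback of $\boxtimes_x\mathcal F_x$, where $\mathcal F_x$ is a direct image from the base-point-free locus of $Z_x$. Likewise the closure of the space of sections is locally a product.*

*(ii) Bubbles*

In this subsection $X$ is defined over an algebraically closed field. Let $\mathcal B_j(y)$ be the space of free maps $g$ of degree $j$ with $g(\infty)=y$. It is smooth of dimension $\iota j$.

Let $Q_j(y)\supset\mathcal B_j(y)$ be the space of quasimaps from $\mathbb P^1$ which have value $y$ and no base point at $\infty$, and whose base points all have multiplicity at least $3/\iota$. Rescaling the coordinate makes $Q_j(y)$ a weighted affine cone with vertex $w^jy$.

**Proposition 3.3.** *Assume (B1) and (B2). For all large $j$ and every $y\in X$:*

*(a) $\dim\big(Q_j(y)\smallsetminus\mathcal B_j(y)\big)\le\iota j-2$.*

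*(b) In every irreducible component of $\mathrm{Mor}_j$, the free maps with $g(\infty)=y$ form a nonempty irreducible variety.*

**Proof.** (a) A free handle with base divisor of degree $i>0$ gives at most $\iota(j-i)+\iota i/3\le\iota j-2$ parameters. Handles that are not free are covered by (B2).

(b) The component has dimension at least $\iota j+n$, so it is generically free. Take its closure in the bundle of cones over $X$, remove the vertices, and divide by $\mathbb G_m$. This gives an irreducible variety $R$, proper and surjective over $X$. By (a), every fibre has pure dimension $\iota j-1$ and consists of free maps outside a closed set of codimension two.

Let $X'\to X$ be the Stein factorization of the normalization of $R$. Every point of $X'$ is the image of a free map, and evaluation is smooth at free maps. Hence $X'\to X$ is étale. By (B2), $X$ is separably rationally connected, hence simply connected [De]. So $X'=X$, and the generic fibre of $R$ is geometrically irreducible.

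Free maps deform with $y$, so every fibre is a specialization of the generic one. It is therefore connected in codimension one: cut it down to a curve by general hyperplanes, and apply the connectedness theorems of Bertini and Zariski. Its free locus is then connected and normal, hence irreducible. ∎

*(iii) Branches*

**Proposition 3.4.** *Let $F=(h,jp)$ be regular, with $p\in P$, and suppose that Proposition 3.3(a) holds for $\mathcal X_p$ in degree $j$. Then every local branch at $F$ of the closure of the space of sections contains the smoothings of $h\cup g$, for some $g\in\mathcal B_j(h(p))$. In particular there is exactly one branch if $\mathcal B_j(h(p))$ is irreducible, and none if it is empty.*

**Proof.** Suppose that the coordinate $x_0$ is nonzero at $h(p)$. On the henselization of $Q_d$ at $F$, Weierstrass division gives
$$x_i/x_0=R_i+P_i/P_0,$$
with $P_0$ monic of degree $j$, $\deg P_i<j$, and $R_i$ regular near $p$. Give the coefficient of $z^{j-m}$ in each polynomial the weight $m$. The coefficients of positive weight vanish exactly on the stratum with base divisor $jp$.

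Let $V$ be a branch. Its dimension exceeds that of this stratum by $\iota j$. Perform the weighted blow-up of $V$ along the coefficients. The exceptional set is a divisor, so its fibre over $F$ has dimension at least $\iota j-1$.

A point of that fibre is a limit of rescalings $f_\tau(\tau w)$ of sections in $V$. It therefore lies in the projectivization of $Q_j(h(p))$. By Proposition 3.3(a), some such limit is a free map $g$ of degree $j$. All the degree is then accounted for, so $f_\tau$ converges to $h\cup g$ on the blow-up of $\Sigma\times\mathbb A^1$ at $(p,0)$.

The space of maps from this family of curves is smooth at $h\cup g$. Distinct branches have no section in common, since the sections near $F$ are unobstructed. So all smoothings of $h\cup g$ lie in $V$, and $V$ depends only on the connected component of $g$. Conversely every $h\cup g$ can be smoothed. ∎

**Corollary 3.5.** *Let $X$ satisfy (B1) and (B2), and let $e$ be large. For large $d$, every component of $\mathrm{Mor}_d$ contains the smoothings of a union $h\cup g$ of free curves with $e\le\deg g\le(N+1)e/\iota$.*

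**Proof.** Use the model $X\times\mathbb P^1$. The condition of having a base point of order at least $e$ at $p$ is given by $(N+1)e$ linear equations. It cuts the closure of the component in a nonempty set of at most that codimension.

A general point of a component of this set is regular, by Corollary 2.5. By Corollary 3.2 it has no base point other than $p$. Its order $j$ at $p$ satisfies $\iota j\le(N+1)e$, by comparing dimensions. Now apply Proposition 3.4. ∎

## §4. Stabilization Maps

We return to the situation of Theorem A. Fix a multiple $e$ of $\nu$ so large that (B3) and Proposition 3.3 hold on the geometric generic fibre for all $j\ge e$. Put $j_0=\max(2e,\,2e(N+1)/\iota)$. Shrink $P$ so that, for $e\le j\le j_0$ and every point $y$ over $P$, Proposition 3.3(a) holds and
$$\mathcal B_j(y)\text{ is irreducible if }\nu\mid j,\text{ and empty otherwise.}\tag{4.1}$$

*(i) Attaching trees*

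Homology is the $\Lambda$-dual of cohomology. For a smooth morphism $\phi:\mathcal V\to S$ of relative dimension $m$, put $\phi_\sharp\Lambda=R\phi_!\Lambda(m)[2m]$. Its stalks compute the homology of the fibres, and
$$R\Gamma(\mathcal V,\phi^*\mathcal S)=R\mathrm{Hom}(\phi_\sharp\Lambda,\mathcal S).$$

**Lemma 4.2.** *Let $S$ be smooth, let $S^\circ\subset S$ be dense and open, and let $\mathcal V|_{S^\circ}\to M$ be a morphism. The induced map from $\mathcal H^{-i}\phi_\sharp\Lambda$ to the constant sheaf $H_i(M)$ extends uniquely from $S^\circ$ to $S$.*

**Proof.** A constant sheaf on $S$ is the direct image of its restriction to $S^\circ$. ∎

A *tree* is a nodal curve $\Gamma$ of genus zero with two distinct smooth points, the root and the mark, and a map to $\mathcal X_b$. The map must send both points to $y$ and be free, possibly constant, on every component.

Attach the root to $h\in M_d(D)$ at $b$, and transfer the base condition to the mark. The resulting map is unobstructed. So it belongs to a space of maps which is smooth over the versal deformation space of the marked curve $\Sigma\cup\Gamma\to\Sigma$. Where no node remains, the fibre is $M_{d+\deg\Gamma}(D)$. Lemma 4.2 gives
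$$s_\Gamma:H_*(M_d(D))\to H_*(M_{d+\deg\Gamma}(D)).$$

We also need bubbles at a moving point. Put $P'=P\smallsetminus(D+b)$ and
$$E_j(d)=\{(p,h,g):p\in P',\ h\in M_{d-j}(D),\ g\in\mathcal B_j(h(p))\}.$$
Let $\pi:E_j(d)\to M_{d-j}(D)$ be the projection. Smoothing the node gives $\alpha:H_*(E_j(d))\to H_*(M_d(D))$. For this we shrink $P$ once more so that its tangent bundle is trivial. Attaching a tree at $b$ defines $s_\Gamma$ on the homology of the spaces $E_j$ as well.

Finally, suppose that $\Gamma$ has a distinguished end component $R$ of degree $j$ which carries neither root nor mark. Smooth all nodes except that of $R$. The general member of this family is a point of $E_j$, so we obtain
$$\sigma_\Gamma:H_*(M_d(D))\to H_*(E_j(d+\deg\Gamma)).$$

**Lemma 4.3.** *The maps $s_\Gamma$ and $\sigma_\Gamma$ are unchanged when $\Gamma$ is deformed or partly smoothed, the node of $R$ being kept in the case of $\sigma_\Gamma$. Composition corresponds to joining trees, root to mark. Moreover $\alpha\sigma_\Gamma=s_\Gamma$ and $\pi\sigma_\Gamma=s_{\Gamma\smallsetminus R}$, and a constant tree gives the identity.*

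**Proof.** Pull the morphism of Lemma 4.2 back to a connected family of trees. It induces a morphism between constant sheaves, which proves the first assertion.

For a composite, restrict to the smooth subvariety of the deformation space on which the nodes to be smoothed last persist. On a dense open part of it, the morphism of Lemma 4.2 is the second map of the composite. By uniqueness it agrees with the composite at the special point. The formula for $\alpha\sigma_\Gamma$ is such a composite. The last two assertions follow from the definitions. ∎

For $\nu\mid j$ and $e\le j\le j_0$, let $\Gamma_j$ be the following tree. One constant component carries the root and the mark, and a member $R$ of $\mathcal B_j(y)$ is attached to it. Write $s_j$ and $\sigma_j$ for the associated maps. By (4.1), $s_j$ does not depend on $R$. The stabilization map is $s=s_e$.

For $2e\le j\le j_0$ we have
$$s_j=s\,s_{j-e}=s_{j-e}\,s,\qquad s\sigma_j=\sigma_js,\qquad\alpha\sigma_j=s_j,\qquad\pi\sigma_j=1.\tag{4.4}$$
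Indeed, a join of two such trees, in either order, deforms to one constant component carrying both bubbles. This proves the commutation formulas. We may then move the two bubbles onto a common constant side component, and smooth that branch to a member of $\mathcal B_j(y)$. This proves the formula for $s_j$.

*(ii) Relative groups*

Two blow-ups of $\Sigma\times\mathbb A^1$ give a family of marked curves with special fibre $\Sigma\cup\Gamma_e$. Let $\mathcal M\to\mathbb A^1$ be the smooth family of unobstructed maps of degree $d$ satisfying our conditions. Away from $0$ it is the product $M_d(D)\times\mathbb G_m$. Its special fibre contains $V=M_{d-e}(D)$ as a closed subscheme.

Let $S$ be the normalization of the henselization of $\mathbb A^1$ at $0$ in a separable closure of its function field. For a complex $\mathcal K$ on $\mathcal M$ put
$$\mathrm{Rel}^i(\mathcal M,\mathcal K)=H^i(\mathcal M_S,V;\mathcal K).$$
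We use the same notation for the related families below, and write $\mathrm{Rel}_i$ for the dual with constant coefficients.

If $\mathcal K$ is locally acyclic over $\mathbb A^1$, then $H^*(\mathcal M_S,\mathcal K)$ is the cohomology of the geometric generic fibre. Writing $\mathrm{Rel}_i(d,D)=\mathrm{Rel}_i(\mathcal M)$, we therefore have an exact sequence
$$H_i(M_{d-e}(D))\xrightarrow{s}H_i(M_d(D))\to\mathrm{Rel}_i(d,D)\xrightarrow{\partial}H_{i-1}(M_{d-e}(D))\xrightarrow{s}\cdots.$$

**Lemma 4.5.** *Let $(\mathcal M,V)$ be such a pair, with a morphism to a variety $J$ which is constant in the $\mathbb G_m$-direction. Suppose that $\mathcal M\to J\times\mathbb A^1$ and $V\to J$ are smooth, and that the relative homology of every fibre over $J$ vanishes in degrees $\le m$. Then for $\mathcal S\in D^{\ge\kappa}(J)$ we have $\mathrm{Rel}^i(\mathcal M,\mathcal S)=0$ for $i\le m+\kappa$. The same holds for a complex which is such a pullback only Zariski locally on $J$.*

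**Proof.** Let $K$ and $K'$ be the $\sharp$-images of $\Lambda$ on $J$ from the general fibre of $\mathcal M$ and from $V$. Specialization gives a morphism $K'\to K$, and restriction to $V$ is obtained from it by applying $R\mathrm{Hom}(-,\mathcal S)$. Its cone has stalks in degrees $\le-m-1$, by hypothesis. This gives the vanishing. The last assertion follows from the Čech spectral sequence. ∎

## §5. Homology Stabilization

We prove Theorem A in the following form, by induction on $t$:
$$\mathrm{Rel}_i(d,D)=0\quad\text{for }i\le t,\quad\text{if }d\ge c(t+1)+c'\deg D.\tag{5.1}$$
For $t=-1$ there is nothing to prove.

Put
$$\kappa(j)=\max\big(0,\lceil\iota j\rceil-2e(N+1)\big).$$
First choose $c'$ large. Then choose $c$ large, and such that
$$c\cdot\max(\kappa(j),1)\ge(1+ac')j+j_0\qquad\text{for all }j\ge2e.\tag{5.2}$$
Until the last step we assume only that $d\ge c(t+1)+c'\deg D-j_0$.

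By (2.2), these choices make the dimension of $M_d(D)$ exceed the bound of Corollary 2.5 by more than $t$ plus any preassigned constant. The same holds when $d$ is lowered by a bounded amount.

*(i) Forcing a base point*

Fix $p\in P'$. Let $Y\subset Q_d$ be the locus with a base point of order at least $2e$ at $p$. Let $Y^\circ\subset Y$ be the open set of regular quasimaps with no base point on $D+b$. Put $\mathcal G=\mathcal F|_Y$.

**Proposition 5.3.** *The restriction $H^i(M_d(D))=H^i(Q_d,\mathcal F)\to H^i(Y^\circ,\mathcal G)$ is bijective for $i\le t+1$. The same holds with $d-e$ in place of $d$.*

**Proof.** Let $w$ be the least dimension of a component of $M_d(D)$. We use three facts from [BBD, §4.1]:

* Direct image under an immersion preserves ${}^pD^{\ge w}$.
* A complex in ${}^pD^{\ge w}$ on an affine variety has no compactly supported cohomology below degree $w$.
* Restriction to the zero set of a function lowers the bound $w$ by at most one.

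Thus $\mathcal F\in{}^pD^{\ge w}$. The scheme $Q_d$ is closed in a projective bundle over $\mathrm{Pic}^d\Sigma$, and $Y$ is cut out, locally over $\mathrm{Pic}^d\Sigma$, by $2e(N+1)$ linear forms. So $Q_d\smallsetminus Y$ is covered by a number of affine open sets which is independent of $d$. Hence $H^i_c(Q_d\smallsetminus Y,\mathcal F)=0$ for $i<w-O(1)$, and we may replace $Q_d$ by $Y$.

Next, $\mathcal G\in{}^pD^{\ge w-2e(N+1)}$. Its cohomology with supports in a closed set of dimension $m$ therefore vanishes below degree $w-2e(N+1)-m$. By Corollary 2.5 we may discard the quasimaps which are not regular.

At a regular quasimap, the condition defining $Y$ involves only the factor $Z_p$ of Corollary 3.2. For $x\ne p$, the factor $\mathcal F_x$ is a direct image from the base-point-free locus. So $\mathcal G$ has no local cohomology along the base locus of $Z_x$, or along any subset of it. In particular we may discard the quasimaps with a base point on $D+b$. ∎

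*(ii) The strata*

Let $\mathcal Q\supset\mathcal M$ be the family over $\mathbb A^1$ of regular quasimaps which satisfy our conditions and have no base point on $D$, at the mark, or on $\Gamma_e$. Define $\mathcal F$, $\mathcal Y\subset\mathcal Q$ and $\mathcal G$ as before. The role of $V$ is played by the quasimaps of degree $d-e$ on $\Sigma$ with $\Gamma_e$ attached.

By Proposition 3.1, $\mathcal Q$ is locally smooth over $\mathbb A^1\times\prod Z_x$, and this closed subscheme is locally smooth over $\prod Z_x$. Here $x$ runs through the base points. All the complexes we use come from $\prod Z_x$. They are therefore locally acyclic, and their formation commutes with restriction to the closed subscheme. Proposition 5.3 and the five lemma give
$$\mathrm{Rel}^t(\mathcal M,\Lambda)\cong\mathrm{Rel}^t(\mathcal Y,\mathcal G).\tag{5.4}$$

Filter $\mathcal Y$ by the degree $j\ge2e$ of the base divisor. The locus of degree $j$ consists of a closed part $\mathcal Y_j$, where the base divisor is $jp$, and its complement. As in the last proof, $\mathcal G$ has no local cohomology along the complement. Let $\mathcal C_j$ be the $!$-restriction of $\mathcal G$ to $\mathcal Y_j$.

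Let $J_j$ be the variety of sections of $\mathcal X$ over the divisor $ajp$. The strata have four properties.

1. The map $\mathcal Y_j\to J_j\times\mathbb A^1$ which records the jet of the handle is smooth. By (2.3), its fibres over $J_j$ are exactly the families defining $\mathrm{Rel}_*(d-j,D+ajp)$.

2. The complexes $\mathcal C_j$ and $\mathcal G|_{\mathcal Y_j}$, and the maps $\mathcal C_j\to\mathcal G|_{\mathcal Y_j}\leftarrow\Lambda$, are pulled back from $J_j$, Zariski locally on $J_j$. Indeed, if we trivialize $\mathcal L$ so that $x_0(F)=z^j$, the image of $(h,jp)$ in $Z_p$ depends only on this jet.

3. $\mathcal C_j\in D^{\ge\kappa(j)}$. This follows from the perverse bound on $\mathcal G$, since the dimension of the space of sections near $\mathcal Y_j$ exceeds that of $\mathcal Y_j$ by $\iota j$.

4. If $\kappa(j)=0$, then $j\le j_0$. By Proposition 3.4 and (4.1), $\mathcal H^0(\mathcal G|_{\mathcal Y_j})=\Lambda$ when $\nu\mid j$, and $\mathcal G$ vanishes near $\mathcal Y_j$ otherwise.

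By (5.2) and the inductive hypothesis,
$$\mathrm{Rel}_i(d-j,D+ajp)=0\quad\text{for }i\le t-\max(\kappa(j),1).\tag{5.5}$$

Let $\mathcal E_j$ be the family over $\mathbb A^1$ which compares $E_j(d-e)$ with $E_j(d)$. The node at $p$ can be smoothed independently of the degeneration at $b$. So $\alpha$ and $\pi$ induce maps of the long exact sequences.

**Proposition 5.6.** *The group $\mathrm{Rel}_t(d,D)$ is the sum of the images of the maps $\alpha:\mathrm{Rel}_t(\mathcal E_j)\to\mathrm{Rel}_t(d,D)$, where $\nu\mid j$ and $2e\le j\le j_0$. For these $j$, the map $\pi:\mathrm{Rel}_t(\mathcal E_j)\to\mathrm{Rel}_t(d-j,D)$ is bijective.*

**Proof.** We begin with $\pi$. Over $M_{d-j}(D)\times P'$, the space $E_j(d)$ is pulled back from the space of bubbles. The latter is smooth over $\mathcal X|_{P'}$ with nonempty connected fibres.

By Proposition 2.4 we may remove the locus where $H^1(h^*T(-D-b-p))\ne0$, without changing homology in degrees $\le t+1$. Evaluation at $p$ is then smooth, with fibres $M_{d-j}(D+p)$. So the cone of the map from $\Lambda$ to the direct image of $\Lambda$ from $\mathcal E_j$ is the pullback of a complex in degrees $\ge1$ on $\mathcal X|_{P'}$.

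By induction and Lemma 4.5, this cone has no relative cohomology in degrees $\le t$. The connected factor $P'$ does not affect the lowest relative group. Hence $\pi$ is bijective on $\mathrm{Rel}_t$. The same argument applies over $\mathcal Y_j$ with $p$ fixed.

Now let $\xi\ne0$ belong to the group (5.4). Take the first open set of the filtration on which $\xi$ is nonzero. There $\xi$ comes from a nonzero class in $\mathrm{Rel}^t(\mathcal Y_j,\mathcal C_j)$, for some $j$. Properties 1–3, (5.5) and Lemma 4.5 force $\kappa(j)=0$. Property 4 then gives $\nu\mid j$ and $j\le j_0$.

The map $\mathcal C_j\to\mathcal G|_{\mathcal Y_j}$ is injective on $\mathcal H^0$, so its cone lies in degrees $\ge0$. By property 4, the cone of $\Lambda\to\mathcal G|_{\mathcal Y_j}$ lies in degrees $\ge1$. Two more applications of Lemma 4.5 give
$$\mathrm{Rel}^t(\mathcal Y_j,\mathcal C_j)\hookrightarrow\mathrm{Rel}^t(\mathcal Y_j,\mathcal G)\cong\mathrm{Rel}^t(\mathcal Y_j,\Lambda).$$
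So $\xi$ restricts to a nonzero class $\xi'\in\mathrm{Rel}^t(\mathcal Y_j,\Lambda)$. By the first part, $\pi^*\xi'\neq0$ on the part of $\mathcal E_j$ lying over $\mathcal Y_j\times\{p\}$.

Contracting the bubble to a base point maps the smoothing family to $\mathcal Q$. This induces a morphism from the pullback of $\mathcal F$ to the nearby cycles $\Lambda$ of the smoothing, compatible with $\Lambda\to\mathcal F$. Hence $\pi^*\xi'$ is the restriction of $\alpha^*\xi$. Thus $\alpha^*\xi\ne0$, which is the dual of our first assertion. ∎

*(iii) Moving the bubble to the base point*

Take $j$ as in Proposition 5.6 and $r\in\mathrm{Rel}_t(\mathcal E_j)$. Write $[x]$ for the image of an absolute class in a relative group. For $x\in H_t(M_{d-j}(D))$, (4.4) gives
$$\alpha[\sigma_jx]=[s\,s_{j-e}x]=0.\tag{5.7}$$

Put $z=\partial\pi r$, so that $sz=0$. Then $s\sigma_jz=\sigma_jsz=0$, and so $\sigma_jz=\partial r'$ for some $r'\in\mathrm{Rel}_t(\mathcal E_j)$. Since $\partial\pi(r-r')=0$, we can write $\pi(r-r')=[x]=\pi[\sigma_jx]$. As $\pi$ is injective, $r=r'+[\sigma_jx]$. Therefore
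$$\partial\alpha r=\alpha\sigma_jz=s_{j-e}\,sz=0.$$
By Proposition 5.6, $\partial$ vanishes on $\mathrm{Rel}_t(d,D)$. We have proved this for all $d\ge c(t+1)+c'\deg D-j_0$.

Finally, suppose that $d\ge c(t+1)+c'\deg D$. The last conclusion applies to $d-j$, so $\partial\pi r=0$. Hence $r=[\sigma_jx]$ for some $x$, and $\alpha r=0$ by (5.7). Proposition 5.6 now gives $\mathrm{Rel}_t(d,D)=0$. This proves (5.1) and Theorem A. ∎

## §6. Counting Sections

Take $D=0$, and enlarge $\mathbb F$ so that $P$ has a rational point $b$. Let $S_d(y)\supset M_d(0)$ be the space of all sections of degree $d$ with $f(b)=y$.

**Lemma 6.1.** *There is $A$, independent of $y$, such that $\sum_i\dim H^i_c(S_d(y),\mathbb Q_\ell)\le A^{d+1}$.*

**Proof.** Consider first the quasimaps with value $y$ and no base point at $b$. Choose a finite map $x:\Sigma\to\mathbb P^1$, and write $\mathcal L=\mathcal L_0\otimes x^*\mathcal O(m)$ with $\deg\mathcal L_0$ bounded. Stratify the relevant Picard varieties by finitely many affine sets, over which the direct images of $\mathcal L_0$, and of the finitely many bundles occurring in the equations, split.

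On each stratum, $F$ is a vector of polynomials in $x$ with $O(d)$ coefficients. These are subject to $O(d)$ equations of bounded degree. By [Ka, Theorem 12], a subscheme of $\mathbb A^m$ defined by $r$ equations of degree at most $\rho$ has total compactly supported Betti number at most $3(\rho+2)^{m+r}$. This is exponential in $d$.

This space of quasimaps is stratified by the products $S_{d-j}(y)\times\mathrm{Sym}^j(\Sigma\smallsetminus b)$, with $S_d(y)$ open. The total Betti numbers of the symmetric powers are $O(j+1)$. The lemma follows by induction on $d$. ∎

**Proof of Theorem B.** Let $y\in\mathcal X_b(\mathbb F_q)$. The map $s$ does not depend on the chosen bubble, so it commutes with Frobenius. It raises the dimension of a component by $\iota e$. By Proposition 2.4, $S_d(y)\smallsetminus M_d(0)$ has dimension at most $(1-\varepsilon)\iota d+O(1)$.

Theorem A and Poincaré duality therefore give Frobenius-equivariant isomorphisms
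$$H^{i-2\iota e}_c(S_{d-e}(y),\mathbb Q_\ell)(-\iota e)\cong H^i_c(S_d(y),\mathbb Q_\ell)\qquad\text{for }i\ge2(\iota-2\theta)d+2C.$$
Here $\theta>0$ and $C$ are independent of $q$ and $y$.

By Deligne [Del], the eigenvalues of Frobenius on $H^i_c$ have absolute value at most $q^{i/2}$. Put $n_d=q^{-\iota d}\,\#S_d(y)(\mathbb F_q)$. The trace formula and Lemma 6.1 give
$$|n_d-n_{d-e}|\le2A^{d+1}q^{C-2\theta d}.\tag{6.2}$$
If $q^\theta\ge A$, then $n_d$ converges along each residue class modulo $e$, with error $O(q^{-\theta d})$. Summing over $y$ gives the asymptotic formula. Repeating the argument with $e+\nu$ in place of $e$ shows that the limits are periodic modulo $\nu$.

It remains to show that some limit is positive. The generic fibre is separably rationally connected, so there is a section over $\bar{\mathbb F}$ [dJS]. Attaching very free curves in fibres and smoothing gives unobstructed sections of arbitrarily large degree $d_1$ [Ko, II.7 and IV.6].

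Enlarge $\mathbb F$ so that one of them, its value $y$ at $b$, and its geometric component are defined over $\mathbb F$. By (2.2) and the Lang–Weil estimate, $n_{d_1}\ge\frac12q^{-C'}$ for large $q$, with $C'$ independent of $d_1$. Choose $d_1$ with $\theta d_1>C+C'$. For large $q$, the sum of the bounds (6.2) over $d>d_1$ is then smaller than $n_{d_1}$. Hence $c_{d_1}>0$. ∎

## §7. Varieties Satisfying Batyrev's Conditions

*(i) Characteristic zero*

We use two known results. The first is Fujita's spectrum conjecture, proved by Di Cerbo and by Han and Li [HL]. In a fixed dimension, the Fujita invariants of smooth projective varieties with big and nef Cartier divisors take only finitely many values above any positive number.

The second is [Be, Theorem 1.3.1, with the choices of §§1.4.1–1.4.2]. Let $\mathcal N$ be a component of the space of very free curves whose evaluation map is surjective with irreducible general fibre, and let $x$ be very general. Take $h\in\mathcal N$ with $h(0)=x$, and put $\gamma(u)=h(u/(u-1)^2)$. Then the telescope of the space of holomorphic spheres based at $x$, under gluing $\gamma$, is weakly equivalent to $\Omega^2X$ by the natural comparison map.

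**Proof of Theorem C(i).** A rational curve $Y$ has $a(Y)=2/(-K_X\cdot Y)$. This gives (B1).

By the spectrum theorem there is $\varepsilon>0$ with $a(Y)\le1-\varepsilon$ for all proper subvarieties. Suppose that an irreducible family of maps of degree $j$ sweeps out such a $Y$. Its general member is free on a resolution of $Y$, so the family has dimension at most $(1-\varepsilon)\iota j+n$.

Now let $W$ be an irreducible family with $\mu(g)<m$. Fix the jet of order $m$ at one point, at the cost of at most $nm$ dimensions. Tangent vectors to the remaining family are sections of $g^*T_X(-m)$, and these do not span the tangent space at a general point. So that family does not dominate $X$. Hence
$$\dim W\le(1-\varepsilon)\iota j+n+nm.$$
Taking $m=\lceil\delta j\rceil$ with $\delta$ small gives (B2).

For (B3), let $\Pi$ be the set of components of degree at least $e$, with $e$ large. By Proposition 3.3(b), gluing and smoothing make $\Pi$ a commutative semigroup. It is finitely generated, by Corollary 3.5.

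By Proposition 3.3(b) and (B2), any $\sigma\in\Pi$ can serve as $\mathcal N$ in Beraldo's theorem. Hence two elements of equal degree become equal after adding a multiple of any given $\sigma$.

Fix $\zeta\in\Pi$. Comparing multiples of $\sigma$ and $\zeta$ of equal degree shows that $\zeta$ is a summand of a multiple of each generator $\sigma$. So for every $m$, all elements of large degree have $m\zeta$ as a summand.

In the Noetherian ring $\mathbb Z[\Pi\cup\{0\}]$, the annihilators of the powers of $\zeta$ stabilize. So there is one $m$ such that $\tau+m\zeta=\tau'+m\zeta$ whenever $\tau$ and $\tau'$ have equal degree. Thus each large degree contains at most one component. The degrees that occur form a semigroup, which contains all large multiples of their greatest common divisor $\nu$. ∎

*(ii) Specialization*

**Proof of Theorem C(ii).** Condition (B1) concerns finitely many degrees, so it holds over a dense open subset of $B$.

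The proof of Proposition 2.4 uses (B2) only in degrees $j\le\lambda$. After shrinking $B$, it applies with uniform constants to $X'\times\mathbb P^1$ for every geometric fibre $X'$. Its conclusion is (B2) for $X'$ in all degrees. The thresholds in Proposition 3.3 and Corollary 3.5 are then uniform as well.

Fix a large multiple $e$ of $\nu$. Shrink $B$ so that (4.1) holds in all fibres, and so that (B3) holds on a long interval of degrees beyond these thresholds. We extend (B3) by induction on the degree $d$, in the manner of Harris, Roth and Starr [HRS].

By Corollary 3.5, each component of $\mathrm{Mor}_d$ contains the smoothings of some $h\cup g$ with $e\le j=\deg g\le j_0$. Hence $\nu\mid d$. By induction and (4.1), such unions form an irreducible family, so the component depends only on $j$.

By induction again, $h$ degenerates to a union of free curves $h'\cup g'$ with $\deg g'=e$. We may let $g$ be attached to $h'$. Smoothing $h'\cup g$ first shows that $j$ and $e$ give the same component. Existence for $\nu\mid d$ follows by gluing. ∎

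*(iii) The double loop space*

We end with the setting of [BHM].

**Corollary 7.1.** *Let $X$ be as in Theorem C(i), with a very general base point. There are $c_0>0$ and $c_1$ such that the inclusion*
$$\mathrm{Hol}_d(\mathbb P^1,X)^*\longrightarrow\Omega^2_dX$$
*induces an isomorphism in integral homology in degrees at most $c_0d-c_1$.*

**Proof.** Every curve through a very general point is free. So the left side is a space $M_d(0)$ for the model $X\times\mathbb P^1$, up to a shift of the degree.

Beraldo's gluing map induces $s_\gamma$ on homology. The double covers $h(\epsilon u/(u-1)^2)$ degenerate, as $\epsilon\to0$, to a constant component with one free bubble. By Lemma 4.3, a large power of $s_\gamma$ is therefore our map $s$.

Theorem A, applied for every prime $\ell$, shows that $s$ is an isomorphism on integral homology in a linear range. In that range the homology equals the homology of the telescope, which is that of $\Omega^2_dX$. ∎
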